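\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{exple}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bic}{\mathrm{Bic}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Hom}{Hom}

\title[Biclosed sets, reflection orders and Mikado braids]{Biclosed sets, reflection orders and Mikado braids in arbitrary Coxeter groups}
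\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two conjectures of Dyer for all Coxeter groups: the biclosed sets of positive roots form a complete lattice, in which the join is the closure of the union, and the maximal chains of this lattice are the reflection orders. The proof attaches a biclosed set to every torsion class of a preprojective algebra, by reducing representations of its deformations, and reaches arbitrary Coxeter groups by folding. We deduce that every Mikado braid in every Artin group has a linear Rouquier complex, and hence a positive expansion in the Kazhdan--Lusztig basis.
\end{abstract}

\maketitle

\noindent\textbf{AMS 2020 Mathematics Classification}: 20F55, 20F36, 20C08, 16G20.

\tableofcontents

\section{Introduction}

Let $(W,S)$ be a Coxeter system with positive roots $\Phi^+$ and Artin group $A_W$. A subset of $\Phi^+$ is \emph{closed} if it contains every root which is a nonnegative combination of two of its elements. It is \emph{biclosed} if its complement is closed too. The finite biclosed sets are the inversion sets of the elements of $W$. Thus the poset $\Bic(W)$ of all biclosed sets, known as the \emph{extended weak order}, contains the weak order of $W$ and equals it when $W$ is finite. In the finite case it is a lattice, and the classical Garside structure of $A_W$ rests on this fact. The weak order of an infinite group is never a lattice.

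Biclosed sets are also the parameters for \emph{Mikado braids}. To $x\in W$ and $A\in\Bic(W)$, Dyer \cite[Section 9]{Dnil} attaches a lift $x_A\in A_W$ of $x$, in which $A$ prescribes the sign of each crossing. For finite $W$ these lifts are the quotients $\mathbf{u}^{-1}\mathbf{w}$ of two canonical positive lifts. They include all simple dual braids, by work of Digne and Gobet \cite{DG}, Baumeister and Gobet \cite{BG}, and Licata and Queffelec \cite{LQ}; see \cite{DW} for a uniform proof. A main reason for the interest in this result is that such quotients expand positively in the Kazhdan--Lusztig basis. For infinite $W$ there are many more Mikado braids, and their positivity was an open question \cite{Gob}.

Little has been known about infinite biclosed sets in general. Dyer conjectured that they are the initial sections of the reflection orders introduced in \cite{D93}, and that they complete the weak order to a lattice; see \cite[Section 2]{Dweak}. Our purpose is to prove these conjectures and to deduce the positivity of all Mikado braids. We write $\overline{U}$ for the smallest closed set containing $U\subseteq\Phi^+$.

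\begin{theorem}\label{thm:A}
Let $(W,S)$ be any Coxeter system. For every family $(A_i)$ of biclosed sets, the set $\overline{\bigcup_i A_i}$ is biclosed. In particular $\Bic(W)$ is a complete lattice.
\end{theorem}

\begin{theorem}\label{thm:B}
Every maximal chain of $\Bic(W)$ is the set of initial sections of a unique reflection order. In particular every biclosed set is an initial section of a reflection order.
\end{theorem}

\begin{theorem}\label{thm:C}
For all $x\in W$ and $A\in\Bic(W)$, the Rouquier complex of the Mikado braid $x_A$ is linear. The image of $x_A$ in the Hecke algebra lies in $\sum_{w\in W}\ZZ_{\geq0}[v^{\pm1}]\,C_w$.
\end{theorem}

To our knowledge, the lattice property was previously established for finite groups, for affine groups (Wang \cite{Wang} in rank three, Barkley and Speyer \cite{BS} in general), and for the universal Coxeter group of rank three \cite{Six}. Dyer \cite{Dweak} proved the formula for those joins which exist in the ordinary weak order. Theorem~\ref{thm:B} was known for finite and affine groups (see \cite{Dweak,BS}). The positivity in Theorem~\ref{thm:C} is due to Dyer and Lehrer \cite{DL} for finite Weyl groups. Gobet \cite{Gob}, building on Elias and Williamson \cite{EW}, proved Theorem~\ref{thm:C} when $A$ or its complement is finite.

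The proof of Theorem~\ref{thm:A} has three steps.
\begin{itemize}
\item \textbf{Step 1.} We call \emph{model} a complete lattice which maps to $\Bic(W)$ and satisfies three axioms, each involving a single simple reflection. If a model exists, then the map is onto and sends joins to closures of unions (Section~\ref{sec:models}).
\item \textbf{Step 2.} If all labels of $W$ are $2$, $3$ or $\infty$, the torsion classes of a preprojective algebra form a model (Section~\ref{sec:torsion}). A root belongs to the set attached to a torsion class $\cT$ if the corresponding representation of a deformed preprojective algebra has a reduction in $\cT$.
\item \textbf{Step 3.} Every Coxeter group of finite rank unfolds to one with labels $2,3,\infty$. The biclosed sets of the latter which are compatible with the folding form a model for the former (Section~\ref{sec:lattice}).
\end{itemize}
Theorem~\ref{thm:B} comes out of the same argument. It allows us to reach any Mikado braid from the positive lift, and also from the negative lift, by changing one crossing at a time. Each of these two paths gives one half of the linearity in Theorem~\ref{thm:C} (Section~\ref{sec:mikado}).

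The idea of comparing biclosed sets with torsion classes is not new. In simply-laced finite type the two lattices are isomorphic by a theorem of Mizuno \cite{Miz}. Baumann, Kamnitzer and Tingley \cite{BKT} attach torsion classes to biclosed sets in affine type, and Dana, Speyer and Thomas \cite{DST} study preprojective algebras with Dyer's conjecture in view. The reflection functors below are those of \cite{CBH,BK}, and the way we modify a reduction is borrowed from Langton \cite{Lan}. Unfoldings go back to Lusztig \cite{Lus}; see \cite{Cri,Par,HL} for constructions like the one used here.

\section{Biclosed sets and Mikado braids}

\subsection{Roots and lines}\label{sub:lines}

Our reference for Coxeter groups is \cite{BB}. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and bilinear form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$, which is $-1$ if $m_{st}=\infty$. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system, $s_\gamma$ the reflection in $\gamma\in\Phi$, and $N(w)=\Phi^+\cap w\Phi^-$. If $w=s_1\cdots s_n$ is reduced, then $N(w)$ consists of the roots $s_1\cdots s_{j-1}\alpha_{s_j}$.

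The \emph{depth} of $\gamma\in\Phi^+$ is $\dep(\gamma)=(\ell(s_\gamma)+1)/2$. If $\gamma$ is not simple, there is $s\in S$ with $(\gamma,\alpha_s)>0$. We call any such $s$ a \emph{descent} of $\gamma$. It satisfies $\ell(ss_\gamma s)=\ell(s_\gamma)-2$, so that
\begin{equation}\label{eq:descent}
\dep(s\gamma)=\dep(\gamma)-1,\qquad \{\alpha_s\}\cup sN(s_{s\gamma})\subseteq N(s_\gamma).
\end{equation}

A root lies \emph{between} two distinct positive roots if it is a combination of them with positive coefficients. For instance $\gamma$ lies between $\alpha_s$ and $s\gamma$ if $s$ is a descent of $\gamma$. A simple root never lies between two positive roots.

A \emph{line} is the set $\Psi$ of all positive roots in the plane spanned by two distinct positive roots. By \cite{D90} and \cite[Section 3]{D91}, it is the positive system of a dihedral reflection subgroup $W_\Psi$. We call the two simple roots $\alpha,\beta$ of $W_\Psi$ the \emph{ends} of $\Psi$. They satisfy $(\alpha,\beta)\leq0$, and in angular order $\Psi$ reads
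\[
\gamma_1=\alpha,\ \ \gamma_2=s_\alpha\beta,\ \ \gamma_3=s_\alpha s_\beta\alpha,\ \ \dots,\ \ \delta_3=s_\beta s_\alpha\beta,\ \ \delta_2=s_\beta\alpha,\ \ \delta_1=\beta .
\]
Let $m=|\Psi|\leq\infty$. If $m$ is finite then $\gamma_j=\delta_{m+1-j}$. For $2k\leq m+1$ we say that $\gamma_k$ and $\delta_k$ have \emph{level} $k$ in $\Psi$. We will use the following facts.
\begin{enumerate}[(L1)]
\item We have $s_\alpha\gamma_j=\delta_{j-1}$ for $j\geq2$, and $N(s_\alpha)\cap\Psi=\{\alpha\}$. The roots of $\Psi$ having positive product with $\alpha$ are the $\gamma_k$ with $2k\leq m+1$.
\item If $\rho$ has smaller level than $\gamma$ in $\Psi$, then $\dep(\rho)<\dep(\gamma)$.
\item If $\alpha_s\in\Psi$, then $\alpha_s$ is an end. Otherwise $s\Psi$ is a line, and $s$ preserves angular order, ends and levels.
\item There is $w\in W$ such that $w\alpha$ is simple and $w\beta$ is positive.
\end{enumerate}
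Here (L1) is a computation in a dihedral group and (L3) is clear. In (L2) we have $s_\rho<s_\gamma$ in the Bruhat order of $W_\Psi$, hence in that of $W$ by \cite[Theorem 1.4]{D91}. For (L4), note that a descent $s$ of $\alpha$ has $\alpha_s\notin\Psi$, since $(\alpha,\beta)\leq0$; now use (L3) and induction on $\dep(\alpha)$.

\subsection{Biclosed sets}

A subset $A\subseteq\Phi^+$ is biclosed if and only if it meets every line in an initial or a final segment of the angular order. By induction on depth, a nonempty biclosed set contains a simple root.

For any $A\subseteq\Phi^+$ put $\widehat A=A\cup-(\Phi^+\setminus A)$. The group $W$ acts on the subsets of $\Phi^+$ by $w\cdot A=\Phi^+\cap w\widehat A$, so that $\widehat{w\cdot A}=w\widehat A$. Explicitly,
\[
s\cdot A=sA\cup\{\alpha_s\}\ \text{ if }\alpha_s\notin A,\qquad s\cdot A=s(A\setminus\{\alpha_s\})\ \text{ if }\alpha_s\in A.
\]
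This action preserves $\Bic(W)$, by (L1) and (L3). The map $A\mapsto s\cdot A$ preserves inclusions between sets which agree at $\alpha_s$.

\begin{lemma}\label{lem:criterion}
Let $\mathcal A$ be a $W$-stable family of subsets of $\Phi^+$. Assume that every member of $\mathcal A$ which contains both ends of a line contains that line. Then $\mathcal A\subseteq\Bic(W)$.
\end{lemma}

\begin{proof}
Let $A\in\mathcal A$ and let $\Psi$ be a line with ends $\alpha,\beta$. Suppose that $u\alpha,u\beta\in\widehat A$ for some $u\in W_\Psi$. The hypothesis, applied to $u^{-1}\cdot A$, gives $u\Psi\subseteq\widehat A$. Hence $A\cap\Psi=\Psi\cap u\Psi$, which is an initial or final segment.

Suppose that there is no such $u$. The pairs $\{u\alpha,u\beta\}$ include $\{\gamma_{j+1},-\gamma_j\}$, $\{\delta_{j+1},-\delta_j\}$ and $\{\alpha,\beta\}$. So $\gamma_{j+1}\in A$ implies $\gamma_j\in A$, and $\delta_{j+1}\in A$ implies $\delta_j\in A$, while $A$ misses one of the two ends. Again $A\cap\Psi$ is an initial or final segment.
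\end{proof}

A \emph{reflection order} \cite{D93} is a total order on $\Phi^+$ such that $\rho<\gamma<\rho'$ whenever $\rho<\rho'$ and $\gamma$ lies between $\rho$ and $\rho'$. Equivalently, it is a total order all of whose initial sections (that is, lower sets) are biclosed.

\subsection{Mikado braids}

Let $\bs\in A_W$ be the generator corresponding to $s\in S$.

\begin{definition}[{\cite[Section 9]{Dnil}}]
Let $A\in\Bic(W)$ and let $s_1\cdots s_n$ be a word for $x\in W$. The \emph{Mikado braid} $x_A$ is $\bs_1^{\varepsilon_1}\cdots\bs_n^{\varepsilon_n}$, where $\varepsilon_j=-1$ if $s_1\cdots s_{j-1}\alpha_{s_j}\in\widehat A$, and $\varepsilon_j=1$ otherwise.
\end{definition}

The word need not be reduced, and $x_A$ does not depend on it. Indeed, the two letters of a factor $ss$ get opposite signs. Along one side of a braid relation the sign changes at most once, and the other side carries the reversed sequence of signs, so the two signed words are equal in $A_W$. It follows that $x_A$ depends only on $x$ and $A\cap N(x)$, and that
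\begin{equation}\label{eq:cocycle}
(xy)_A=x_A\,y_{x^{-1}\cdot A}\qquad\text{for all }x,y\in W.
\end{equation}

\begin{exple}
The braid $x_\emptyset$ is the canonical positive lift $\mathbf x$. Since $N(u^{-1})=u^{-1}\cdot\emptyset$, formula \eqref{eq:cocycle} gives $(u^{-1}w)_{N(u^{-1})}=\mathbf u^{-1}\mathbf w$. For finite $W$ we thus recover the Mikado braids of \cite{BG}. Now let $S=\{r,s,t\}$ with all labels infinite. The set $\{\gamma\in\Phi^+\mid\theta(\gamma)>0\}$ is biclosed for every $\theta\in V^*$, and $N(rst)$ is a basis of $V$. So $\mathbf r\,\bs^{-1}\mathbf t$ is a Mikado braid. In the free group $A_W$ it is neither a left nor a right quotient of positive elements.
\end{exple}

\section{Models for the extended weak order}\label{sec:models}

In this section we reduce Theorem~\ref{thm:A} to the construction of an auxiliary lattice.

\subsection{Definition}

\begin{definition}
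A \emph{model} for $(W,S)$ consists of a complete lattice $L$ with least element $0$, an order-preserving map $b:L\to\Bic(W)$, and for each $s\in S$ an involution $T\mapsto s\cdot T$ of the set $L$ with $b(s\cdot T)=s\cdot b(T)$. Setting
\[
L_s^+=\{T\in L\mid\alpha_s\in b(T)\},\qquad L_s^-=L\setminus L_s^+,\qquad a_s=s\cdot0,
\]
we require the following for all $s\in S$.
\begin{enumerate}[(M1)]
\item The set $L_s^-$ is closed under arbitrary joins. In particular it contains $0$.
\item The map $T\mapsto s\cdot T$ is an isomorphism of posets $L_s^-\to L_s^+$.
\item If $T\in L_s^-$, then $s\cdot(T\vee a_s)\leq T\vee a_s$.
\end{enumerate}
\end{definition}

Fix a model. By (M1) the set $b(0)$ contains no simple root. Hence $b(0)=\emptyset$ and $b(a_s)=\{\alpha_s\}$. By (M2), $a_s$ is the least element of $L_s^+$. Both $L_s^+$ and $L_s^-$ are closed under nonempty joins, so (M2) also gives
\begin{equation}\label{eq:joins}
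s\cdot\textstyle\bigvee_iT_i=\bigvee_i s\cdot T_i\quad\text{for a nonempty family contained in $L_s^+$ or in $L_s^-$.}
\end{equation}
Finally, applying $b$ to (M3) shows that
\begin{equation}\label{eq:stable}
b(T\vee a_s)\setminus\{\alpha_s\}\ \text{ is stable under the reflection $s$, for all }T\in L_s^-.
\end{equation}

\subsection{Joins in a model}

Say that $\gamma$ is \emph{reducible} in a biclosed set $Y$ if, in some line, it lies between two roots of $Y$ whose levels are smaller than that of $\gamma$.

\begin{lemma}\label{lem:reducible}
Let $s$ be a descent of $\gamma$ and let $Y\in\Bic(W)$. If $s\gamma$ is reducible in $s\cdot Y$, then $\gamma$ is reducible in $Y$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a line showing that $s\gamma$ is reducible. If $\alpha_s\notin\Psi$, use the line $s\Psi$ and (L3). Otherwise number $\Psi$ so that $\gamma_1=\alpha_s$. By (L1) we have $\gamma=\gamma_k$ with $2k\leq m+1$, and $s\gamma=\delta_{k-1}$ has level $k-1$. So $s\cdot Y$ contains roots $\gamma_i$ and $\delta_j$ with $i,j\leq k-2$. In particular $k\geq3$. Being closed, $s\cdot Y$ contains $\gamma_{k-1}$ and $\delta_{k-2}$. These two roots are exchanged by $s$, so they lie in $Y$. Their levels are smaller than $k$, and $\gamma$ lies between them.
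\end{proof}

\begin{proposition}\label{prop:joins}
For every family $(T_i)$ in $L$ we have $b(\bigvee_iT_i)=\overline{\bigcup_ib(T_i)}$.
\end{proposition}

\begin{proof}
We may assume that the family is nonempty. Put $T=\bigvee_iT_i$. The set $b(T)$ is closed and contains every $b(T_i)$. By (L2) and induction on depth, it is therefore enough to prove that
\begin{center}
every $\gamma\in b(T)\setminus\bigcup_ib(T_i)$ is reducible in $b(T)$.
\end{center}
We prove this for all families at once, by induction on $\dep(\gamma)$. By (M1) the root $\gamma$ is not simple. Let $s$ be a descent of $\gamma$.

Assume first that the family is contained in $L_s^+$ or in $L_s^-$. By \eqref{eq:joins}, $s\cdot T$ is the join of the $s\cdot T_i$. The root $s\gamma$ lies in $b(s\cdot T)$ and in no $b(s\cdot T_i)$. By induction it is reducible in $s\cdot b(T)$, and Lemma~\ref{lem:reducible} applies.

Otherwise $a_s\leq T$, so $T$ is the join of the elements $T_i\vee a_s$ of $L_s^+$. If $\gamma$ lies in no $b(T_i\vee a_s)$, we are in the case just treated. Suppose that $\gamma\in b(T_i\vee a_s)$. Then $T_i\vee a_s\neq T_i$, so $T_i\in L_s^-$, and \eqref{eq:stable} gives $s\gamma\in b(T_i\vee a_s)\subseteq b(T)$. Now $\gamma$ lies between the roots $\alpha_s$ and $s\gamma$ of $b(T)$, and both have smaller level by (L1).
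\end{proof}

\begin{proposition}\label{prop:onto}
The map $b$ is surjective.
\end{proposition}

\begin{proof}
We claim that for every $A\in\Bic(W)$ and $\gamma\in A$ there is $T_\gamma\in L$ with $\gamma\in b(T_\gamma)\subseteq A$. Proposition~\ref{prop:joins} then gives $A=b(\bigvee_{\gamma\in A}T_\gamma)$.

We use induction on $\dep(\gamma)$. If $\gamma=\alpha_s$, take $a_s$. Otherwise let $s$ be a descent of $\gamma$, and choose $T'$ with $s\gamma\in b(T')\subseteq s\cdot A$. If $\alpha_s\in s\cdot A$, replace $T'$ by $T'\vee a_s$; by Proposition~\ref{prop:joins} we still have $b(T')\subseteq s\cdot A$. Now $b(T')$ and $s\cdot A$ agree at $\alpha_s$. Hence $\gamma\in b(s\cdot T')\subseteq A$.
\end{proof}

Combining the two propositions with \eqref{eq:stable}, we obtain

\begin{corollary}\label{cor:model}
If $(W,S)$ has a model, then the following hold.
\begin{enumerate}[\rm(J1)]
\item The closure of any union of biclosed sets is biclosed.
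\item If $A$ is biclosed and $\alpha_s\notin A$, then $\overline{A\cup\{\alpha_s\}}\setminus\{\alpha_s\}$ is stable under the reflection $s$.
\end{enumerate}
\end{corollary}

\section{Biclosed sets from torsion classes}\label{sec:torsion}

Throughout this section $S$ is finite and $m_{st}\in\{2,3,\infty\}$ for all $s\neq t$. We construct a model for $(W,S)$.

\subsection{Reflection functors}

Take a quiver with vertex set $S$ and $n_{st}=-2(\alpha_s,\alpha_t)\in\{0,1,2\}$ arrows between distinct vertices $s,t$. Add a reversed arrow $\bar a$ for each arrow $a$, with $\bar{\bar a}=a$. Put $\epsilon(a)=1$ for the original arrows and $\epsilon(a)=-1$ for the added ones. Let $\cO=\RR[[\hbar]]$ and $K=\RR((\hbar))$, and let $D$ be one of the rings $\cO$, $K$ and $\RR=\cO/\hbar\cO$.

Consider free $D$-modules $M_s$ of finite rank, with a linear map $M_a:M_t\to M_s$ for each arrow $a:t\to s$. Put $\widetilde M_s=\bigoplus_{a:t\to s}M_t$ and
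\[
\out_s=(M_{\bar a})_a:M_s\to\widetilde M_s,\qquad \inn_s=(\epsilon(a)M_a)_a:\widetilde M_s\to M_s .
\]
For $\lambda\in V^*$, we call $M$ a \emph{$\lambda$-representation over $D$} if $\inn_s\out_s=\hbar\lambda(\alpha_s)$ for all $s$. Its \emph{dimension} is $\dim M=\sum_s\operatorname{rank}(M_s)\,\alpha_s$. Over $\RR$ the condition does not involve $\lambda$, and we get the category $\mathcal M$ of finite-dimensional modules over the preprojective algebra. Let $E_s\in\mathcal M$ be the module of dimension $\alpha_s$. A module supported at $s$ is a sum of copies of $E_s$.

We say that $M$ is \emph{$s$-injective} if $\out_s$ is split injective, and \emph{$s$-surjective} if $\inn_s$ is surjective. Replacing $M_s$ by the image of $\inn_s$ gives an $s$-surjective subrepresentation $M^{s}\subseteq M$. Over a field, $\ker\out_s$ is a subrepresentation supported at $s$, and $M/\ker\out_s$ is $s$-injective.

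We recall the reflection functors of \cite{CBH,BK}. If $M$ is $s$-injective, then $\Sigma_sM$ is obtained by replacing $M_s$ by $\operatorname{coker}\out_s$, the new map $\inn'_s$ being the projection. If $M$ is $s$-surjective, then $\Sigma_s^*M$ is obtained by replacing $M_s$ by $\ker\inn_s$, the new map $\out_s'$ being the inclusion. In both cases the other new map is determined by
\[
\out'_s\inn'_s=\out_s\inn_s-\hbar\lambda(\alpha_s).
\]
This gives $\inn'_s\out'_s=-\hbar\lambda(\alpha_s)$. Looking at the diagonal blocks, we see that $\inn_t\out_t$ increases by $n_{st}\hbar\lambda(\alpha_s)$ for $t\neq s$. So the result is an $s\lambda$-representation, where $s\lambda=\lambda\circ s$. The following properties are read off from the definitions.
\begin{enumerate}[(R1)]
\item The functor $\Sigma_s$ is an equivalence from $s$-injective $\lambda$-representations to $s$-surjective $s\lambda$-representations, with inverse $\Sigma_s^*$. Both functors act on dimensions by $s$, and both commute with base change from $\cO$ to $K$ or $\RR$.
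\item If $D=K$ and $\lambda(\alpha_s)\neq0$, then every $\lambda$-representation is $s$-injective and $s$-surjective, and $\out_s\inn_s-\hbar\lambda(\alpha_s)$ induces an isomorphism $\Sigma_s\cong\Sigma_s^*$. So $\Sigma_s$ is an equivalence of abelian categories, and $\Sigma_s\Sigma_s\cong\mathrm{id}$.
\item If $\hbar\lambda(\alpha_s)=0$ in $D$ and $M$ is $s$-injective, then $\inn_s$ induces a morphism $\Sigma_sM\to M$ which is the identity away from $s$. Its image is $M^s$.
\end{enumerate}

\subsection{Torsion classes}

A \emph{torsion class} is a nonempty class of modules in $\mathcal M$ closed under quotients and extensions. Equivalently, it is a class of the form ${}^\perp\mathcal Y=\{M\mid\Hom(M,\mathcal Y)=0\}$. The torsion classes form a complete lattice $L$ under inclusion.

Let $\mathcal I_s$ and $\mathcal S_s$ be the full subcategories of $s$-injective and $s$-surjective modules in $\mathcal M$. They are defined by $\Hom(E_s,M)=0$ and $\Hom(M,E_s)=0$ respectively. Thus $\mathcal S_s$ is a torsion class, and a torsion class fails to contain $E_s$ exactly when it is contained in $\mathcal S_s$.

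\begin{lemma}\label{lem:tors}
The map $\cT\mapsto\Sigma_s(\cT\cap\mathcal I_s)$ is an isomorphism from the poset of torsion classes containing $E_s$ onto the poset of those not containing $E_s$.
\end{lemma}

\begin{proof}
In a full subcategory $\mathcal C$, call \emph{orthogonal class} a class $\mathcal C\cap{}^\perp\mathcal Y$ with $\mathcal Y\subseteq\mathcal C$. By (R1), $\Sigma_s$ identifies the orthogonal classes of $\mathcal I_s$ with those of $\mathcal S_s$.

The torsion classes containing $E_s$ are the ${}^\perp\mathcal Y$ with $\mathcal Y\subseteq\mathcal I_s$. Such a class contains $M$ if and only if it contains $M/\ker\out_s\in\mathcal I_s$. So $\cT\mapsto\cT\cap\mathcal I_s$ identifies them, as a poset, with the orthogonal classes of $\mathcal I_s$.

For $M\in\mathcal S_s$ and $Y\in\mathcal M$ we have $\Hom(M,Y)=\Hom(M,Y^s)$, and $Y^s\in\mathcal S_s$. So the orthogonal classes of $\mathcal S_s$ are exactly the torsion classes contained in $\mathcal S_s$.
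\end{proof}

This isomorphism and its inverse together define an involution $\cT\mapsto s\cdot\cT$ of $L$. The element $a_s=s\cdot0$ is the class of modules supported at $s$.

\begin{lemma}\label{lem:M3}
Let $E_s\notin\cT$ and $\cT^+=\cT\vee a_s$. Then $s\cdot\cT^+\subseteq\cT^+$.
\end{lemma}

\begin{proof}
The class $\mathcal C=\{M\mid M^s\in\cT^+\}$ contains $\cT$ and $E_s$, and is closed under quotients. It is also closed under extensions. Indeed, let $M'\subseteq M$ with $M',M/M'\in\mathcal C$. Then $M^s\cap M'$ contains $(M')^s$ with quotient supported at $s$, so it lies in $\cT^+$; and $M^s/(M^s\cap M')\cong(M/M')^s\in\cT^+$. Hence $\cT^+\subseteq\mathcal C$.

Now let $M\in\cT^+\cap\mathcal I_s$. By (R3), $\Sigma_sM$ maps onto $M^s\in\cT^+$ with kernel supported at $s$. Thus $\Sigma_sM\in\cT^+$.
\end{proof}

\subsection{The set of roots of a torsion class}

For $\cT\in L$ and $\lambda\in V^*$, let $\cT_\lambda$ be the class of $\lambda$-representations over $K$ which are isomorphic to $\Lambda\otimes K$ for some $\lambda$-representation $\Lambda$ over $\cO$ with $\Lambda/\hbar\Lambda\in\cT$. This class is closed under quotients, as one sees by taking the image of $\Lambda$.

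\begin{lemma}\label{lem:transport}
\begin{enumerate}[\rm(1)]
\item If $E_s\in\cT$ and $X\in\cT_\lambda$ is $s$-injective, then $\Sigma_sX\in(s\cdot\cT)_{s\lambda}$.
\item If $E_s\notin\cT$ and $X\in\cT_\lambda$, then $X$ is $s$-surjective and $\Sigma_s^*X\in(s\cdot\cT)_{s\lambda}$.
\item If $\lambda(\alpha_s)\neq0$, then for any $\cT$ we have $X\in\cT_\lambda$ if and only if $\Sigma_sX\in(s\cdot\cT)_{s\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (2), write $X=\Lambda\otimes K$ with $\Lambda/\hbar\Lambda\in\cT$.

(1) Enlarge $\Lambda$ to $\Lambda^+\subseteq X$ by replacing $\Lambda_s$ with $\{x\in X_s\mid\out_s(x)\in\widetilde\Lambda_s\}$. As $\out_s$ is injective, $\Lambda^+$ is an $s$-injective $\lambda$-representation over $\cO$, and $\Lambda^+\otimes K=X$. The map $\Lambda/\hbar\Lambda\to\Lambda^+/\hbar\Lambda^+$ has its image in $\cT$ and its cokernel supported at $s$. Hence $\Lambda^+/\hbar\Lambda^+\in\cT\cap\mathcal I_s$. By (R1), $\Sigma_s\Lambda^+$ has its reduction in $s\cdot\cT$.

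(2) The reduction of $\Lambda$ is $s$-surjective, hence so is $\Lambda$ by Nakayama's lemma. By (R1), $\Sigma_s^*\Lambda$ has its reduction in $\Sigma_s^*\cT\subseteq s\cdot\cT$.

(3) One implication follows from (1), (2) and (R2). For the other, apply the first to $s\cdot\cT$, $s\lambda$ and $\Sigma_sX$.
\end{proof}

Say that $\lambda$ is \emph{adapted} to $\gamma\in\Phi^+$ if it vanishes on $\gamma$ and on no other root of $N(s_\gamma)$. Since $\Phi$ is countable, there is even a $\lambda$ which vanishes on $\gamma$ and on no other positive root.

\begin{lemma}\label{lem:adapted}
If $\lambda$ is adapted to $\gamma$, then up to isomorphism there is a unique $\lambda$-representation $X(\gamma,\lambda)$ over $K$ of dimension $\gamma$. For $\cT\in L$, the condition $X(\gamma,\lambda)\in\cT_\lambda$ does not depend on the adapted form $\lambda$.
\end{lemma}

\begin{proof}
If $\gamma=\alpha_s$, the first claim is clear and the condition reads $E_s\in\cT$. Otherwise fix a descent $s$ of $\gamma$. By \eqref{eq:descent}, $\lambda(\alpha_s)\neq0$ and $s\lambda$ is adapted to $s\gamma$. Both claims follow by induction on depth from (R2) and Lemma~\ref{lem:transport}(3).
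\end{proof}

\begin{definition}
Let $b(\cT)$ be the set of those $\gamma\in\Phi^+$ such that $X(\gamma,\lambda)\in\cT_\lambda$ for $\lambda$ adapted to $\gamma$.
\end{definition}

The map $b$ preserves inclusions, and $\alpha_s\in b(\cT)$ if and only if $E_s\in\cT$. Moreover
\begin{equation}\label{eq:equivariant}
b(s\cdot\cT)=s\cdot b(\cT).
\end{equation}
At the root $\alpha_s$ this is clear. For $\gamma\neq\alpha_s$, apply Lemma~\ref{lem:transport}(3) with a form $\lambda$ which vanishes on $\gamma$ and on no other positive root.

\begin{exple}
In type $A_2$, let $\gamma=\alpha_s+\alpha_t$. A representation of dimension $\gamma$ over $\cO$, for $\lambda$ adapted to $\gamma$, consists of two maps $\cO\rightleftarrows\cO$ whose product is $\hbar$ times a unit. Exactly one of them is invertible. So $\gamma\in b(\cT)$ if and only if $\cT$ contains one of the two indecomposable modules of dimension $\gamma$.
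\end{exple}

To see that $b(\cT)$ is biclosed, we let $\lambda$ vanish on a whole line.

\begin{proposition}\label{prop:line}
If $b(\cT)$ contains both ends of a line $\Psi$, then it contains $\Psi$.
\end{proposition}

\begin{proof}
Suppose not, and let $\gamma\in\Psi\setminus b(\cT)$ have minimal depth $n+1$. Applying descents, we write $\gamma=s_1\cdots s_n\alpha_r$ with $s_1\cdots s_nrs_n\cdots s_1$ reduced. Put $w_j=s_1\cdots s_j$ and $\rho_j=w_{j-1}\alpha_{s_j}$. The root $\rho_j$ is positive of depth at most $j\leq n$. Hence
\begin{equation}\label{eq:earlier}
\rho_j\in\Psi\ \Longrightarrow\ \rho_j\in b(\cT).
\end{equation}
Choose $\lambda$ vanishing on $\Psi$ and on no other positive root. Put $\lambda_j=\lambda\circ w_j$, and let $\Psi_j$ be the line of positive roots on which $\lambda_j$ vanishes. Define $\cT^0=\cT$ and $\cT^j=s_j\cdot\cT^{j-1}$, so that $b(\cT^j)=w_j^{-1}\cdot b(\cT)$ by \eqref{eq:equivariant}.

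For $j=n,n-1,\dots,0$ we construct a $\lambda_j$-representation $Y_j$ over $K$ such that
\begin{enumerate}[(a)]
\item $\Hom(X,Y_j)=0$ for all $X\in\cT^j_{\lambda_j}$;
\item the dimension of each composition factor of $Y_j$ is an end of $\Psi_j$;
\item $w_j(\dim Y_j)\in\gamma+\sum_{l>j}\ZZ_{\geq0}\,\rho_l$.
\end{enumerate}
Let $Y_n$ be the representation of dimension $\alpha_r$. Since $\gamma\notin b(\cT)$, we have $E_r\notin\cT^n$. By Lemma~\ref{lem:transport}(2) every $X\in\cT^n_{\lambda_n}$ is $r$-surjective, which gives (a). Properties (b) and (c) are clear.

Assume that $Y_j$ is constructed, and write $s=s_j$. If $\lambda_j(\alpha_s)\neq0$, put $Y_{j-1}=\Sigma_sY_j$. Then (a) follows from Lemma~\ref{lem:transport}(3), (b) from (R2) and (L3), and (c) from (R1).

Suppose that $\lambda_j(\alpha_s)=0$. Then $\lambda_{j-1}=\lambda_j$, and $\alpha_s$ is an end of $\Psi_{j-1}=\Psi_j$. Moreover $\rho_j\in\Psi$, so \eqref{eq:earlier} gives $E_s\in\cT^{j-1}$. Put $Y_{j-1}=\Sigma_s^*(Y_j^s)$. By (R3), $Y_{j-1}$ and $Y_j$ have the same composition factors apart from those of dimension $\alpha_s$, whence (b). We have $\dim Y_j^s=\dim Y_j-c\alpha_s$ for some $c\geq0$, so $w_{j-1}(\dim Y_{j-1})=w_j(\dim Y_j)+c\rho_j$, whence (c). To prove (a), let $X\in\cT^{j-1}_{\lambda_{j-1}}$. Since $Y_{j-1}$ is $s$-injective, every morphism $X\to Y_{j-1}$ factors through $X/\ker\out_s$. So we may assume that $X$ is $s$-injective. Then
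\[
\Hom(X,Y_{j-1})\cong\Hom(\Sigma_sX,Y_j^s)\subseteq\Hom(\Sigma_sX,Y_j)=0,
\]
because $\Sigma_sX\in\cT^j_{\lambda_j}$ by Lemma~\ref{lem:transport}(1). This completes the construction.

By (c) we have $Y_0\neq0$. By (b), the dimension of a simple subrepresentation of $Y_0$ is an end $\alpha$ of $\Psi$. The form $\lambda$ is adapted to $\alpha$ by (L1), so this subrepresentation is $X(\alpha,\lambda)$. It lies in $\cT_\lambda$ because $\alpha\in b(\cT)$. This contradicts (a).
\end{proof}

\begin{corollary}\label{cor:small}
The lattice of torsion classes is a model for $(W,S)$. Hence {\rm(J1)} and {\rm(J2)} hold for all Coxeter systems of finite rank with labels in $\{2,3,\infty\}$.
\end{corollary}

\begin{proof}
The sets $b(\cT)$ are biclosed by \eqref{eq:equivariant}, Proposition~\ref{prop:line} and Lemma~\ref{lem:criterion}. Axiom (M1) holds since $L_s^-$ consists of the torsion classes contained in $\mathcal S_s$. Axioms (M2) and (M3) are Lemmas~\ref{lem:tors} and~\ref{lem:M3}.
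\end{proof}

\section{Biclosed sets form a lattice}\label{sec:lattice}

In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}. In the first two subsections $S$ is finite and the labels are arbitrary.

\subsection{Unfolding}

Let $Z=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the pairs $\{s,t\}$ whose label $m_e=m_{st}$ satisfies $3\leq m_e<\infty$. Define a Coxeter system $(\check W,S\times Z)$ as follows. The label between two distinct generators $(s,z)$ and $(t,z')$ is
\begin{itemize}
\item $3$, if $e=\{s,t\}$ is one of the above pairs, $|z_e-z'_e|=1$, and all other coordinates of $z$ and $z'$ agree;
\item $\infty$, if $m_{st}=\infty$ and $z=z'$;
\item $2$ otherwise.
\end{itemize}
Let $\check\Phi\subseteq\check V$ be its root system. For $s\in S$, let $\check s$ be the product of the commuting generators $(s,z)$, $z\in Z$. If $3\leq m_{st}<\infty$, the diagram on $\{s,t\}\times Z$ is a disjoint union of diagrams of type $A_{m_{st}-1}$, and $\check s\check t$ is a Coxeter element in each of them. So $\check s\check t$ has order $m_{st}$. If $m_{st}=2$, then $\check s$ and $\check t$ commute. Hence $s\mapsto\check s$ extends to a homomorphism $w\mapsto\check w$ from $W$ to $\check W$.

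Define a linear map $p:\check V\to V$ by $p(\alpha_{(s,z)})=\prod_e\sin(z_e\pi/m_e)\,\alpha_s$; the coefficients are positive. The identity $\sin(j-1)\theta+\sin(j+1)\theta=2\cos\theta\sin j\theta$ gives $p\circ\check s=s\circ p$. Thus $p\circ\check w=w\circ p$ for all $w\in W$.

\begin{exple}
Type $B_2$ unfolds to two copies of $A_3$, and $I_2(5)$ to two copies of $A_4$.
\end{exple}

The \emph{fibre} of $\gamma\in\Phi$ is $P(\gamma)=\{\rho\in\check\Phi\mid p(\rho)\in\RR_{>0}\gamma\}$. We have
\[
P(\alpha_s)=\{\alpha_{(s,z)}\mid z\in Z\},\qquad P(w\gamma)=\check wP(\gamma).
\]
Hence every fibre is a nonempty set of pairwise orthogonal roots, and the image of $s_\gamma$ in $\check W$ is the product of the reflections in the roots of $P(\gamma)$. Distinct fibres are disjoint, and $P(\gamma)\subseteq\check\Phi^+$ if $\gamma\in\Phi^+$. Some roots of $\check\Phi$ may belong to no fibre.

\begin{lemma}\label{lem:fibres}
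Let $\Psi\subseteq\Phi^+$ be a line with ends $\alpha,\beta$. Then $P(\gamma)\subseteq\overline{P(\alpha)\cup P(\beta)}$ for all $\gamma\in\Psi$.
\end{lemma}

\begin{proof}
We first show that $(\alpha',\beta')\leq0$ for $\alpha'\in P(\alpha)$ and $\beta'\in P(\beta)$. If not, then $\xi=p(s_{\alpha'}\beta')$ has the form $x\beta-y\alpha$ with $x,y>0$, so it is not proportional to a root. For every $w\in W$, the vector $w\xi$ is the image of a root of $\check\Phi$, so its nonzero coefficients all have the same sign. As $w\xi\notin\RR\alpha_s$, the vectors $w\xi$ and $sw\xi$ have a nonzero coefficient in common. Hence this sign is independent of $w$. But if $w$ is as in (L4), then $w\xi$ has a positive coefficient. Exchanging the roles of $\alpha$ and $\beta$ gives a $w$ for which it has a negative one. This is a contradiction.

So the products of distinct elements of $\Delta=P(\alpha)\cup P(\beta)$ are nonpositive. They lie in $\frac12\ZZ$, hence in $\{0,-\frac12\}\cup(-\infty,-1]$. By \cite[Theorem 4.4]{D90}, a set of positive roots with this property is the canonical simple system of the reflection subgroup $W'$ which it generates. A positive root of $W'$ which is not in $\Delta$ lies between an element of $\Delta$ and a positive root of $W'$ of smaller depth in $W'$. Hence all positive roots of $W'$ lie in $\overline\Delta$. Finally, $W'$ contains the image of $W_\Psi$, and $\gamma\in W_\Psi\{\alpha,\beta\}$. So $P(\gamma)$ consists of positive roots of $W'$.
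\end{proof}

\subsection{A model inside $\Bic(\check W)$}

By Corollary~\ref{cor:small}, $\Bic(\check W)$ is a complete lattice satisfying (J1) and (J2). In particular a join contains a simple root only if one of its terms does.

Fix $s\in S$ and write $P=P(\alpha_s)$. Every subset of $P$ is biclosed. The map $B\mapsto\check s\cdot B=\check sB\cup P$ is an isomorphism from the poset of biclosed sets disjoint from $P$ onto the poset of those containing $P$. Both posets are closed under nonempty joins, so this map and its inverse preserve nonempty joins. We also have
\begin{equation}\label{eq:fold}
\check s\cdot(B\vee P)=(B\vee P)\setminus P\qquad\text{if }B\cap P=\emptyset .
\end{equation}
Indeed, for $\alpha\in P$ the set $B\vee(P\setminus\{\alpha\})$ does not contain $\alpha$. By (J2), the reflection $s_\alpha$ stabilizes $(B\vee P)\setminus\{\alpha\}$. It fixes the other roots of $P$, so it stabilizes $(B\vee P)\setminus P$. Hence so does $\check s$.

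For $d\geq1$, let $L_d$ be the set of those $B\in\Bic(\check W)$ such that, for every $\gamma\in\Phi^+$ of depth at most $d$, the fibre $P(\gamma)$ is contained in $B$ or disjoint from $B$. Put $L=\bigcap_dL_d$. Since $s$ raises depths by at most one, we have $\check s\cdot L_d\subseteq L_{d-1}$ for $d\geq2$. Thus $L$ is stable under $W$.

\begin{lemma}\label{lem:sublattice}
Each $L_d$ is closed under arbitrary joins in $\Bic(\check W)$. Hence so is $L$.
\end{lemma}

\begin{proof}
We have $\emptyset\in L_d$. Let $Y$ be the join of a nonempty family $(B_i)$ in $L_d$. If $d=1$, then $Y\in L_1$ because the relevant fibres consist of simple roots. Let $d>1$, so that $Y\in L_{d-1}$ by induction. Let $\gamma$ have depth $d$, let $s$ be a descent of $\gamma$, and put $P=P(\alpha_s)$. As $P(\gamma)=\check sP(s\gamma)$, it suffices to show that $\check s\cdot Y\in L_{d-1}$.

If no $B_i$ meets $P$, then $\check s\cdot Y=\bigvee_i\check s\cdot B_i$, which lies in $L_{d-1}$ by induction. Otherwise $P\subseteq Y$, and $\check s\cdot Y=\bigvee_i\check s\cdot(B_i\vee P)$. By induction it is enough to check that each term lies in $L_{d-1}$. If $P\subseteq B_i$, the term is $\check s\cdot B_i$ and we are done. If $B_i\cap P=\emptyset$, it is $(B_i\vee P)\setminus P$ by \eqref{eq:fold}. Here $B_i\vee P\in L_{d-1}$ by induction, and removing the fibre $P$ does not affect the other fibres.
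\end{proof}

\begin{proposition}\label{prop:model}
The lattice $L$, with $s\cdot B=\check s\cdot B$ and $b(B)=\{\gamma\in\Phi^+\mid P(\gamma)\subseteq B\}$, is a model for $(W,S)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sublattice}, $L$ is a complete lattice whose joins are those of $\Bic(\check W)$. The map $b$ preserves inclusions and satisfies $b(s\cdot B)=s\cdot b(B)$. Its values are biclosed by Lemmas~\ref{lem:fibres} and~\ref{lem:criterion}. Axioms (M1) and (M2) follow from the remarks at the beginning of this subsection. Since $a_s=P(\alpha_s)$, axiom (M3) follows from \eqref{eq:fold}.
\end{proof}

\subsection{Joins and maximal chains}

From now on $(W,S)$ is arbitrary.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We prove both (J1) and (J2). If $S$ is finite, they follow from Proposition~\ref{prop:model} and Corollary~\ref{cor:model}. In general, let $J\subseteq S$ be finite and let $\Phi_J^+$ be the set of positive roots supported on $J$. If a root of $\Phi_J^+$ lies between two positive roots, then these belong to $\Phi_J^+$. Hence $\overline U\cap\Phi_J^+=\overline{U\cap\Phi_J^+}$ for all $U\subseteq\Phi^+$. Biclosed sets restrict to biclosed sets of $\Phi_J^+$, and every line is contained in some $\Phi_J^+$. So (J1) and (J2) follow from the case of finite rank.
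\end{proof}

\begin{lemma}\label{lem:cover}
If $B$ covers $A$ in $\Bic(W)$, then $B\setminus A$ is a single root.
\end{lemma}

\begin{proof}
We use induction on the least depth of a root $\gamma\in B\setminus A$. If $\gamma=\alpha_s$, then $B=\overline{A\cup\{\alpha_s\}}$ by (J1). By (J2) the set $B\setminus\{\alpha_s\}$ equals $s\cdot B$, so it is biclosed. It contains $A$, hence equals $A$.

Otherwise let $s$ be a descent of $\gamma$. Then $A$ and $B$ agree at $\alpha_s$, so acting by $s$ identifies the intervals $[A,B]$ and $[s\cdot A,s\cdot B]$. The set $(s\cdot B)\setminus(s\cdot A)=s(B\setminus A)$ contains $s\gamma$, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\mathcal C$ be a maximal chain. Unions and intersections of chains of biclosed sets are biclosed, so $\mathcal C$ is closed under unions and intersections. For $\gamma\in\Phi^+$, let $A_\gamma$ be the largest member of $\mathcal C$ not containing $\gamma$. By maximality, the smallest member containing $\gamma$ covers $A_\gamma$ in $\Bic(W)$. By Lemma~\ref{lem:cover} it is $A_\gamma\cup\{\gamma\}$.

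It follows that the rule ``$\rho<\gamma$ if $\rho\in A_\gamma$'' defines a total order on $\Phi^+$. Every member of $\mathcal C$ is an initial section of it. Conversely, an initial section is a union of sets $A_\gamma\cup\{\gamma\}$, so it belongs to $\mathcal C$ and is biclosed. Thus $<$ is a reflection order. It is unique, since a total order is determined by its initial sections. Finally, every biclosed set belongs to a maximal chain.
\end{proof}

\begin{rmq}
The paper \cite{Dweak} contains further conjectures, such as a description of joins by paths in the Bruhat graph. We make no claim about these.
\end{rmq}

\section{Mikado braids have linear Rouquier complexes}\label{sec:mikado}

It remains to prove Theorem~\ref{thm:C}. The braid $x_A$ only involves the standard parabolic subgroup generated by the support of $x$, so we assume that $S$ is finite.

\subsection{Hecke algebras and Rouquier complexes}

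We follow the conventions of \cite{EW}. The Hecke algebra $H(W)$ is the quotient of $\ZZ[v^{\pm1}]A_W$ by the relations $\bs^2=(v^{-1}-v)\bs+1$. Write $a(\beta)$ for the image of $\beta\in A_W$. Let $(C'_w)$ be the Kazhdan--Lusztig basis with $C'_s=a(\bs)+v$. The other Kazhdan--Lusztig basis is $C_w=\iota(C'_w)$, where $\iota$ is the ring involution which sends $v$ to $-v^{-1}$ and fixes every $a(\beta)$.

Let $R$ be the polynomial ring of a real realization of $W$ as in \cite{EW}. Let $B_w$ be the indecomposable Soergel bimodules and $(1)$ the grading shift. In the bounded homotopy category of Soergel bimodules, consider the complexes
\[
F(\bs)=\big[B_s\to R(1)\big],\qquad F(\bs^{-1})=\big[R(-1)\to B_s\big],
\]
with $B_s$ in cohomological degree $0$. By \cite{Rou}, their tensor products define a complex $F(\beta)$ for every $\beta\in A_W$, up to homotopy equivalence.

Let $\cK_{\geq}$ (resp.\ $\cK_{\leq}$) be the class of complexes which are homotopy equivalent to one whose term of degree $i$ is a sum of bimodules $B_w(j)$ with $j\geq i$ (resp.\ $j\leq i$), for all $i$. A complex is \emph{linear} if it lies in both classes. The minimal representative of a complex is a direct summand of every representative. So linearity means that the term of degree $i$ of the minimal representative is a sum of bimodules $B_w(i)$. Both classes are closed under extensions: in a distinguished triangle $X\to Y\to Z\to X[1]$, the complex $Y$ is equivalent to one with terms $X^i\oplus Z^i$.

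We use two theorems of Elias and Williamson.
\begin{itemize}
\item The split Grothendieck ring of Soergel bimodules is $H(W)$, and $B_w(j)$ has class $v^jC'_w$ \cite[Theorem 1.1]{EW}. The class of $F(\beta)$ is $a(\beta)$.
\item The complex $F(x_\emptyset)$ of the positive lift of any $x\in W$ is linear \cite[Theorem 6.9]{EW}. By duality, so is the complex $F(x_{\Phi^+})$ of the negative lift (see also \cite{Gob}).
\end{itemize}

\subsection{Changing one crossing}

The next lemma says that if a crossing is changed by a cover relation in $\Bic(W)$, then deleting that crossing also gives a Mikado braid. In the Hecke algebra, this is the mechanism behind Dyer's formula for $R$-polynomials in terms of reflection orders \cite{D93}.

\begin{lemma}\label{lem:crossing}
Let $x\in W$ and $\gamma\in N(x)$. Suppose that $A$ and $A\cup\{\gamma\}$ are biclosed and that $\gamma\notin A$. Then there are $\beta_1,\beta_2\in A_W$ and $s\in S$ such that
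\[
x_A=\beta_1\bs\beta_2,\qquad x_{A\cup\{\gamma\}}=\beta_1\bs^{-1}\beta_2,\qquad(s_\gamma x)_A=\beta_1\beta_2 .
\]
\end{lemma}

\begin{proof}
Write $x=ysz$ with $\ell(x)=\ell(y)+1+\ell(z)$ and $\gamma=y\alpha_s$, so that $s_\gamma x=yz$. Put $A'=y^{-1}\cdot A$. Then $\alpha_s\notin A'$, and $A'\cup\{\alpha_s\}=y^{-1}\cdot(A\cup\{\gamma\})$ is biclosed. So $A'$ meets each line $\Psi$ through $\alpha_s$ in $\emptyset$ or in $\Psi\setminus\{\alpha_s\}$. It follows that $sA'=A'$, that is, $s\cdot A'=A'\cup\{\alpha_s\}$.

Since $\gamma\notin N(y)$ and $\alpha_s\notin N(z)$, we may put $\beta_1=y_A=y_{A\cup\{\gamma\}}$ and $\beta_2=z_{A'}=z_{A'\cup\{\alpha_s\}}$. The three formulas now follow from \eqref{eq:cocycle}.
\end{proof}

\begin{lemma}\label{lem:triangles}
Let $\beta_1,\beta_2\in A_W$ be such that $F(\beta_1\beta_2)$ is linear, and put $X^{\pm}=F(\beta_1\bs^{\pm1}\beta_2)$. If $X^+\in\cK_\geq$, then $X^-\in\cK_\geq$. If $X^-\in\cK_\leq$, then $X^+\in\cK_\leq$.
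\end{lemma}

\begin{proof}
Put $G=F(\beta_1\beta_2)$ and $Y=F(\beta_1)\otimes B_s\otimes F(\beta_2)$. The two-term complexes $F(\bs^{\pm1})$ give distinguished triangles
\[
G(1)[-1]\to X^+\to Y\to G(1),\qquad G(-1)\to Y\to X^-\to G(-1)[1].
\]
The complexes $G(1)[-1]$ and $G(-1)[1]$ are linear, while $G(1)\in\cK_\geq$ and $G(-1)\in\cK_\leq$. If $X^+\in\cK_\geq$, the first triangle gives $Y\in\cK_\geq$, and the second then gives $X^-\in\cK_\geq$. If $X^-\in\cK_\leq$, the second triangle gives $Y\in\cK_\leq$, and the first then gives $X^+\in\cK_\leq$.
\end{proof}

\subsection{Linearity and positivity}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We prove linearity for all $A$ at once, by induction on $n=\ell(x)$. The case $n=0$ is trivial. By Theorem~\ref{thm:B}, $A$ is an initial section of a reflection order. Let $\rho_1<\dots<\rho_n$ be the elements of $N(x)$ in this order. Put $X_0=F(x_\emptyset)$ and $X_k=F(x_{A_k})$, where $A_k=\{\rho\in\Phi^+\mid\rho\leq\rho_k\}$. Since $x_A$ depends only on $A\cap N(x)$, the complex $F(x_A)$ is one of the $X_k$. The complexes $X_0$ and $X_n=F(x_{\Phi^+})$ are linear.

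For $1\leq k\leq n$, apply Lemma~\ref{lem:crossing} to the biclosed sets $A_k\setminus\{\rho_k\}$ and $A_k$. It gives $X_{k-1}=F(\beta_1\bs\beta_2)$ and $X_k=F(\beta_1\bs^{-1}\beta_2)$, where $\beta_1\beta_2$ is a Mikado braid lifting $s_{\rho_k}x$. As $\ell(s_{\rho_k}x)<n$, the complex $F(\beta_1\beta_2)$ is linear by induction. So Lemma~\ref{lem:triangles} applies at every step. Going up from $X_0$, we find that all the $X_k$ lie in $\cK_\geq$. Going down from $X_n$, we find that they all lie in $\cK_\leq$. Hence $F(x_A)$ is linear.

Let $m_{w,i}\geq0$ be the multiplicity of $B_w(i)$ in degree $i$ of its minimal representative. Then $a(x_A)=\sum_{w,i}m_{w,i}(-v)^iC'_w$. Applying $\iota$, we obtain
\[
a(x_A)=\sum_{w,i}m_{w,i}\,v^{-i}\,C_w .\qedhere
\]
\end{proof}

\end{document}
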